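\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}

\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\lambda}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ints}{\int^{*}\!}
\newcommand{\sect}[2]{\setcounter{equation}{0}\renewcommand{\theequation}{#1.\arabic{equation}}\begin{center}{\bf\boldmath #2}\end{center}}

\hfill Claude. Autonomous unpublished manuscript
\begin{center}{\bf\boldmath Contour Integrals for the Tracy--Widom Distributions with Rational $\beta$}\end{center}

\begin{abstract}
For every rational $\beta>0$ we express the limiting distribution of the largest eigenvalue of the Gaussian $\beta$-ensemble, and that of each following eigenvalue, as a convergent series of contour integrals of elementary functions. The series come from exact finite $N$ formulas for Dyson Brownian motion with arbitrary initial positions.
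\end{abstract}

\sect{1}{I. Introduction}

In the Gaussian $\beta$-ensemble $N$ real points have joint density proportional to
\begin{equation}\label{ens}
\prod_{i<j}|\la_i-\la_j|^{\beta}\,\prod_i e^{-\beta\la_i^2/4}.
\end{equation}
For every $\beta>0$, any fixed number of the largest of the points $N^{1/6}(\la_i-2\sqrt N)$ converge jointly in law \cite{RRV}. Let $\nu(s)$ be the number of limiting points in $(s,\infty)$, so that $F_\beta(s)=\Pr(\nu(s)=0)$ is the Tracy--Widom distribution. The function $F_2$ is the Fredholm determinant of the Airy kernel \cite{TW1}, while $F_1$ and $F_4$ are square roots of determinants with $2\times2$ matrix kernels \cite{TW2,TW3}. In these three cases, therefore, the distribution is given by a series of explicit integrals.

For other $\beta$ there are characterizations of $F_\beta$ by a random operator and a diffusion \cite{RRV}, by a boundary value problem \cite{BV}, and by functionals of Brownian bridges \cite{GS}. For even $\beta$ the correlation functions are integrals of a Jack hypergeometric series in two sets of variables \cite{DL1}. For $\beta=6$ Rumanov \cite{Ru} found a representation through Painlev\'e II and an auxiliary differential equation, which is studied further in \cite{GIKM,IP,Li}. (See \cite{De} for a discussion of the problem.) We know of no published formula for $F_\beta$ by integrals of elementary functions for any $\beta$ besides $1,2,4$.

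Here we find such a formula for every rational $\beta$. It is simplest when $\beta$ is an integer. Set $\theta=\beta/2$, and for integers $n,m\ge0$ define
\begin{align}
A_{n,m}(s)={}&\frac{\Gamma(1+\theta)^n\,\Gamma(1+1/\theta)^m}{n!\,m!}
\int\frac{\prod_{i<j}|u_i-u_j|^{2\theta}\ \prod_{k<l}|v_k-v_l|^{2/\theta}}{\prod_{i,k}(u_i-v_k)^2}\notag\\
&\times\prod_{i=1}^n e^{-\theta(u_i^3/3-su_i)}\frac{du_i}{2\pi i}\ \prod_{k=1}^m e^{v_k^3/3-sv_k}\frac{dv_k}{2\pi i},\label{A}
\end{align}
where the $u_i$ run up the line ${\rm Re}\,u=-1$ and the $v_k$ up the line ${\rm Re}\,v=1$. We shall prove that for every even $\beta$
\begin{equation}\label{even}
F_\beta(s)=\sum_{j\ge0}(-1)^j\,A_{j,\,\beta j/2}(s),
\end{equation}
and for every odd $\beta$
\begin{equation}\label{odd}
F_\beta(s)=1+\sum_{j\ge1}(-1)^j\Big[A_{2j,\,\beta j}(s)+\Big(\frac\beta2\Big)^{\beta+1}\int_s^\infty A_{2j-2,\,\beta j}(x)\,dx\Big].
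\end{equation}
When $\beta=2$, Cauchy's determinant turns (\ref{even}) into the Fredholm expansion for the Airy kernel. When $\beta=2p/q$ with $p,q$ coprime, $\sum_j(-1)^jA_{qj,pj}$ is the distribution function of the $q$th largest point. To reach the other points, and in particular $F_\beta$, some of the contours have to cross. The general result is Theorem~2, and it extends to spiked ensembles of any finite rank. For irrational $\beta$ our finite $N$ identities hold, but they give no closed formula for $F_\beta$.

The method is to compute the average of
\[\prod_i(s-\la_i)^m\,(s+i0-\la_i)^{-(n-l)\theta}\,(s-i0-\la_i)^{-l\theta}\]
as an $(n+m)$-fold integral. If $\theta$ is rational we can take $m=n\theta$. The moduli then cancel, and what remains is a phase that counts the points to the right of $s$.

Several ingredients are known. Integral formulas for positive powers alone, or negative powers alone, are the dualities of Baker--Forrester \cite{BF} and Desrosiers \cite{D}. Averages of ratios were connected with the deformed Calogero operators of \cite{SV} by Desrosiers and Liu \cite{DL2}. Integrands with the exponents $2\theta$, $2/\theta$, $-2$ go back to Dotsenko and Fateev \cite{DF}, and neutral groups of $q$ particles and $p$ holes appear in Ha's two-point function \cite{Ha}. Our treatment of crossings is modeled on the boundary terms of the supersymmetry method \cite{Ef}.

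\sect{2}{II. Integrals over crossing contours}

Let $\theta>0$, $\theta\ne1$, and let $g$ be an entire function. Our integrand is
\[W_g=\frac{\prod_{i<j}(u_i-u_j)^{2\theta}\ \prod_{k<l}(v_k-v_l)^{2/\theta}}{\prod_{i,k}(u_i-v_k)^2}\ \prod_{i=1}^n g(u_i)^{-\theta}\prod_{k=1}^m g(v_k).\]
Call the $n+m$ variables $z_\alpha$, and give $z_\alpha$ the charge $e_\alpha=\theta$ if it is a $u$ and $e_\alpha=-1$ if it is a $v$. Up to a constant phase,
\[W_g=\prod_{\alpha<\alpha'}(z_\alpha-z_{\alpha'})^{2e_\alpha e_{\alpha'}/\theta}\,\prod_\alpha g(z_\alpha)^{-e_\alpha}.\]
We write
\[\gamma=m-n\theta,\qquad d=n+m+\sum_{\alpha<\alpha'}\frac{2e_\alpha e_{\alpha'}}\theta=\frac{\gamma(\gamma+\theta-1)}\theta .\]
As a function of one $u=u_i$ and one $v=v_k$, the integrand has the form $F(u,v)/(u-v)^2$, where $F$ is a constant times $G(u)^{-\theta}G(v)$ for some function $G$. Hence with $P=\partial_u+\theta\,\partial_v$ we have
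\begin{equation}\label{key}
PF=0\quad\text{when } u=v.
\end{equation}

Each variable runs over its own polygonal contour. The $u$-contours are pairwise disjoint and avoid the zeros of $g$, and the $v$-contours are pairwise disjoint. The factors $g(u)^{-\theta}$ and $g(v)$ will have at least Gaussian decay at the ends. We allow a $u$-contour to cross a $v$-contour transversally, at finitely many points that are not corners.

On the product of two such contours $h=1/(u-v)$ is locally integrable. So, with derivatives taken along the contours,
\[D=\frac{Ph}{\theta-1}\]
is a distribution, and it equals $(u-v)^{-2}$ away from the crossings. We denote by $\ints W_g$ the integral, with respect to $\prod du_i\prod dv_k$, in which every factor $(u_i-v_k)^{-2}$ is replaced by $D(u_i,v_k)$. The product of these distributions makes sense because the factors that are singular at a given point involve disjoint pairs of variables. Concretely, one integrates by parts once near each crossing, and the result converges absolutely. We need two properties of $\int^*$.

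\medskip
(a) {\it The integral is unchanged by a deformation of the contours, even one that creates or removes crossings, provided contours of the same kind stay disjoint, the $u$-contours avoid the zeros of $g$, and the decay at infinity is kept.}
\medskip

Because of the decay it is enough to treat deformations in a bounded region. These can be made in small steps. In each step one arc moves in the interior of a disc $B$ that meets at most one $u$-contour and one $v$-contour, each in a single arc. If only one of them meets $B$, Cauchy's theorem applies. It also applies to the part of the integral where the other variable is outside $B$. When both variables are in $B$, integration by parts gives
\[(\theta-1)\iint FD\,du\,dv=\int[Fh]_{u\text{-ends}}\,dv+\theta\int[Fh]_{v\text{-ends}}\,du-\iint\frac{PF}{u-v}\,du\,dv .\]
By (\ref{key}) the last integrand is analytic in $B\times B$. The ends of the arcs lie on $\partial B$, so none of the three terms changes.

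\medskip
(b) {\it Suppose the $u$-contours are horizontal lines, the $v$-contours are vertical lines, and $\xi$ is a rational function with no poles on them. Then $\ints W_g\,{\rm div}\,\xi=0$, where}
\begin{align*}
{\rm div}\,\xi&=W_g^{-1}\sum_\alpha\partial_{z_\alpha}\big(\xi(z_\alpha)W_g\big)\\
&=\sum_\alpha\Big(\xi'-e_\alpha\,\xi\,\frac{g'}g\Big)(z_\alpha)+\sum_{\alpha<\alpha'}\frac{2e_\alpha e_{\alpha'}}\theta\,\frac{\xi(z_\alpha)-\xi(z_{\alpha'})}{z_\alpha-z_{\alpha'}} .
\end{align*}

To see this put $X=\xi(u)\partial_u+\xi(v)\partial_v$ and $\omega=(\xi(u)-\xi(v))/(u-v)$. As distributions,
\[(u-v)\,\partial_uh=-h,\qquad (u-v)\,\partial_vh=h,\qquad(\partial_u+\partial_v)h=c\,\delta,\]
where $\delta$ is the point mass at the crossing. (The last identity holds because $\partial_u+\partial_v$ is the Cauchy--Riemann operator in $u-v$.) So $Xh=-\omega h+c'\delta$. Since $\xi'(u)=\omega+(u-v)\,\partial_u\omega$ and $\xi'(v)=\omega-(u-v)\,\partial_v\omega$, we also have
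\[(PX-XP)h=\xi'(u)\,\partial_uh+\theta\,\xi'(v)\,\partial_vh=\omega\,Ph-(P\omega)\,h.\]
Together these give $XD=-2\omega D+c''P\delta$. This is the rule obeyed by the function $(u-v)^{-2}$, apart from the term $c''P\delta$.

Now form $\sum_\alpha\partial_{z_\alpha}(\xi W_g)$ with the factors $D$ in place. Its integral is zero. By Leibniz's rule this integral is $\ints W_g\,{\rm div}\,\xi$ plus terms in which one $D$ is replaced by a multiple of $P\delta$. Those terms vanish by (\ref{key}), which proves (b).

\sect{3}{III. The finite $N$ formulas}

Dyson Brownian motion with parameter $\beta=2\theta$, started at $a=(a_1,\dots,a_N)$, is the ordered solution of
\[d\la_i=\theta^{-1/2}\,dB_i+\sum_{j\ne i}\frac{dt}{\la_i-\la_j},\qquad \la(0)=a.\]
It exists and is unique for all $\theta>0$, even when some of the $a_i$ coincide \cite{CL}. Its generator is
\[L=\frac1{2\theta}\sum_i\partial_{a_i}^2+\sum_{i\ne j}\frac1{a_i-a_j}\,\partial_{a_i}.\]
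At time $1$ it has a density, a Gaussian times $\prod|\la_i-\la_j|^{2\theta}$ times a generalized Bessel function, which depends continuously on $\theta$ \cite{BF,Ro}. For $a=0$ this density is (\ref{ens}). For $\beta=1,2,4$ it is the eigenvalue density of a Gaussian matrix plus ${\rm diag}(a)$.

In this section $\la=\la(1)$ and $\nu=\#\{i:\la_i>s\}$. We put
\[Q=e^{2\pi i\theta},\qquad\Phi=e^{i\pi\gamma\nu}\prod_i|s-\la_i|^\gamma,\qquad g_t(z)=e^{(z-s)^2/2t}\prod_i(z-a_i).\]
All powers of differences, including the factors $(u-a_i)^{-\theta}$ of $g_t(u)^{-\theta}$, are principal. Until further notice $\theta$ is irrational and $\gamma>0$.

Take the $v_k$ on upward vertical lines with ${\rm Re}\,v_1>\dots>{\rm Re}\,v_m$. Take the $u_i$ on rightward horizontal lines with ${\rm Im}\,u_1>\dots>{\rm Im}\,u_n$, the last $l$ of them below the real axis and the others above it. Define
\[I_l(t,a)=t^{-d/2}\ints W_{g_t}.\]
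By (a) the exact positions of the lines do not matter. The function $I_l$ is smooth for $t>0$ and symmetric in $a$.

We first show that $\partial_tI_l=LI_l$. Write $g_t'/g_t=\xi_0+\xi_1$, where $\xi_0(z)=\sum_i(z-a_i)^{-1}$ and $\xi_1(z)=(z-s)/t$. With $W=W_{g_t}$, partial fractions give
\[\frac{LW}W=\sum_\alpha\Big(\frac{e_\alpha}2\,\xi_0^2-\frac{e_\alpha^2+(1-\theta)e_\alpha}{2\theta}\,\xi_0'\Big)(z_\alpha)-\sum_{\alpha<\alpha'}\frac{e_\alpha e_{\alpha'}}\theta\,\frac{\xi_0(z_\alpha)-\xi_0(z_{\alpha'})}{z_\alpha-z_{\alpha'}} .\]
Both charges satisfy $e^2+(1-\theta)e=\theta$. Therefore, if $R=\sum_\alpha e_\alpha\xi_0(z_\alpha)\xi_1(z_\alpha)$,
\[\frac{LW}W=-\frac12\,({\rm div}\,\xi_0+R),\qquad \partial_t\log(t^{-d/2}W)=-\frac12\,({\rm div}\,\xi_1+R).\]
The difference is a divergence. So the equation follows from (b), with the $v$-lines chosen to avoid the $a_i$.

Next we let $t\to0$. After the substitution $z_\alpha=s+\sqrt t\,\zeta_\alpha$, with the $\zeta_\alpha$ on fixed lines, $I_l$ is the integral belonging to $g(\zeta)=e^{\zeta^2/2}$ with the extra factor
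\[\prod_i\prod_\alpha(s-a_i+\sqrt t\,\zeta_\alpha)^{-e_\alpha}.\]
For real $x$ and $\zeta$ on a fixed nonreal horizontal line, the ratio $|\zeta-x|/(1+|x|)$ and its reciprocal are $O(1+|\zeta|)$. So the extra factor and its $\zeta$-derivatives are bounded by $\prod_i(\sqrt t+|s-a_i|)^\gamma$ times a fixed polynomial in the $|\zeta_\alpha|$. Hence
\begin{equation}\label{bd}
|I_l(t,a)|\le C\prod_i(\sqrt t+|s-a_i|)^\gamma .
\end{equation}
As $t\to0$ the $i$th part of the extra factor tends to $|s-a_i|^\gamma$ if $a_i<s$, and to $e^{i\pi\gamma}Q^l\,|s-a_i|^\gamma$ if $a_i>s$. Dominated convergence, together with (\ref{bd}) near the points where some $a_i=s$, shows that $I_l$ extends continuously to $t=0$.

By It\^o's formula $I_l(1-t,\la(t))$ is a local martingale on $[0,1)$. By (\ref{bd}) it is dominated by a power of $1+\sup_{t\le1}|\la(t)|$. This is integrable, since $\sqrt\theta\,|\la(t)|$ is a Bessel process. Letting $t\to1$ we obtain
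\begin{equation}\label{lines}
I_l(1,a)=Z_{n,m}\ \E\big[\Phi\,Q^{l\nu}\big],\qquad 0\le l\le n,
\end{equation}
where $Z_{n,m}$ is the value of $\ints W_g$ over the lines for $g(z)=e^{z^2/2}$. From now on $g=g_1$.

We now trade lines for loops. A {\it loop} comes from $-\infty$ below the real axis, passes to the right of all the $a_i$ and to the left of all the $v$-lines, and returns to $-\infty$ above the axis. We take the imaginary part to be nondecreasing along it. Let $J_{r,l}$ be the integral in which $r$ of the $u$-variables are on nested loops, $l$ are on lines below the loops, and the rest are on lines above them. The variables are numbered with the lines first, from top to bottom, and then the loops from the outside in. Thus $J_{0,l}=I_l(1,a)$.

The integrals $J_{r,l+1}$ and $J_{r,l}$ differ only in whether one line passes below or above the loops. Far to the right these two lines cancel by Cauchy's theorem, and by (a) the tip of what remains can be drawn back through the $v$-lines. This makes a new outermost loop. Renumbering replaces $(u-u_j)^{2\theta}$ by $Q\,(u_j-u)^{2\theta}$ for each lower line. So $J_{r,l+1}-J_{r,l}=Q^lJ_{r+1,l}$, and induction from (\ref{lines}) gives
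\[J_{r,l}=Z_{n,m}\ \E\Big[\Phi\,Q^{l(\nu-r)}\prod_{k=0}^{r-1}(Q^{\nu-k}-1)\Big].\]
Recall the Gaussian binomial coefficient
\[\qb\nu r=\prod_{k=1}^r\frac{Q^{\nu-k+1}-1}{Q^k-1}.\]
It is a polynomial in $Q$ with nonnegative coefficients, so its modulus is at most $\binom\nu r$. With this notation
\begin{equation}\label{loops}
J_{r,0}=Z_{n,m}\prod_{k=1}^r(Q^k-1)\ \E\Big[\Phi\qb\nu r\Big],\qquad 0\le r\le n.
\end{equation}

To find $Z_{n,m}$ we use (\ref{loops}) with $N=r=1$, $s=0$ and $a_1=-b\to-\infty$. Then $\la$ is Gaussian with mean $-b$ and variance $1/\theta$, and the right side is
\[Z_{n,m}\,(Q-1)\,e^{i\pi\gamma}\sqrt{\theta/2\pi}\ \Gamma(1+\gamma)\,(\theta b)^{-\gamma-1}e^{-\theta b^2/2}\,(1+o(1)).\]
On the left put $u_n=-b+y/b$, with $y$ on a fixed loop around $0$. Hankel's formula gives $\int y^{-\theta}e^{\theta y}dy=2\pi i\,\theta^{\theta-1}/\Gamma(\theta)$. So by dominated convergence the left side is
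\[\frac{2\pi i\,\theta^{\theta-1}}{\Gamma(\theta)}\ b^{-\gamma-1}e^{-\theta b^2/2}\,(Z_{n-1,m}+o(1)).\]
Comparing the two,
\[Z_{n,m}=(-\theta)^m\,e^{i\pi\theta(n-1)}\,\theta^{-\theta(n-1)}\sqrt{\frac{2\pi}\theta}\ \frac{\Gamma(1-\theta)}{\Gamma(1+m-n\theta)}\ Z_{n-1,m}.\]

When $n=0$ we may merge the $v$-lines. Then $(v_k-v_l)^{2/\theta}$ becomes $e^{\pm i\pi/\theta}|v_k-v_l|^{2/\theta}$, with the upper sign if $v_k$ is the higher point. The sum of the phases over all orderings is
\begin{equation}\label{phase}
\prod_{k=1}^m\frac{\sin(k\pi/\theta)}{\sin(\pi/\theta)} .
\end{equation}
By Mehta's integral \cite[Ch.~4]{F2} the integral over one ordering, without its phase, is $i^m(2\pi)^{m/2}\prod_{k=1}^m\Gamma(k/\theta)/\Gamma(1/\theta)$. It follows that
\begin{align}
Z_{n,m}(\theta)={}&i^m\,e^{i\pi\theta n(n-1)/2}\,(-\theta)^{nm}\,(2\pi)^{(n+m)/2}\,\theta^{-n/2-\theta n(n-1)/2}\notag\\
&\times\prod_{k=1}^n\frac{\Gamma(1-\theta)}{\Gamma(1+m-k\theta)}\ \prod_{k=1}^m\frac{\Gamma(1-1/\theta)}{\Gamma(1-k/\theta)} .\label{Z}
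\end{align}
This is finite and nonzero for irrational $\theta$.

If $r=n$ there are no crossings, and we may merge all the loops into one and all the $v$-lines into one. For two points on the same contour write $\langle z-z'\rangle$ for the later point minus the earlier one, divided by $i$. On a vertical line this is $|z-z'|$. Define
\begin{align*}
{\cal A}_{n,m}[g]=\frac1{n!\,m!}\int&\frac{\prod_{i<j}\langle u_i-u_j\rangle^{2\theta}\prod_{k<l}\langle v_k-v_l\rangle^{2/\theta}}{\prod_{i,k}(u_i-v_k)^2}\\
&\times\prod_i g(u_i)^{-\theta}\frac{du_i}{2\pi i}\ \prod_k g(v_k)\frac{dv_k}{2\pi i}.
\end{align*}
Then $J_{n,0}$ is $(2\pi i)^{n+m}{\cal A}_{n,m}[g]$ times (\ref{phase}) times the analogous product $\prod_{k=1}^n\sin k\pi\theta/\sin\pi\theta$. From (\ref{loops}) and (\ref{Z}) we get
\begin{equation}\label{merged}
\E\Big[\Phi\qb\nu n\Big]=c_{n,m}\,{\cal A}_{n,m}[g],
\end{equation}
where
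\begin{align}
c_{n,m}={}&e^{i\pi n\gamma}\,(2\pi)^{(m-n)/2}\,\theta^{\,n/2+\theta n(n-1)/2-nm}\notag\\
&\times\prod_{k=1}^n\Gamma(\theta)\,\Gamma(1+m-k\theta)\ \prod_{k=1}^m\frac{\Gamma(1/\theta)}{\Gamma(k/\theta)} .\label{c}
\end{align}
Both sides of (\ref{merged}) are continuous in $\theta$. So it holds for all $\theta>0$ for which $\gamma\ge0$. By the same continuity, the two contours in ${\cal A}_{n,m}$ may be deformed, without meeting, for all $\theta$.

The constant simplifies when $m=n\theta$. Apply Gauss's multiplication formula to each $\Gamma(kn/m)$, $1\le k\le m$, and to each $\Gamma(lm/n)$, $1\le l\le n$. In the quotient of the two products the factors $\Gamma(k/m+l/n)$ with $0<k<m$, $0<l<n$ cancel, and one finds
\begin{equation}\label{gauss}
\prod_{k=1}^m\Gamma(k/\theta)=(2\pi)^{(m-n)/2}\,\theta^{(m-n-nm)/2}\prod_{k=0}^{n-1}\Gamma(1+k\theta)\qquad(m=n\theta).
\end{equation}
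Hence $c_{n,m}=\Gamma(1+\theta)^n\,\Gamma(1+1/\theta)^m$ in this case. Finally, if $Q$ is a primitive $q$th root of unity, the $q$-analogue of Lucas's theorem gives $\qb\nu{qj}=\binom{\fl{\nu/q}}j$.

Letting $\theta$ increase to $p/q$ through irrational values, so that $\Phi\to1$, we arrive at the following.

\medskip
\noindent{\bf Theorem 1.} {\it Let $\beta=2p/q$ with $p,q$ coprime, and let $n=qj$, $m=pj$ with $j\ge1$. For Dyson Brownian motion from any initial point $a$, the number $\nu$ of particles in $(s,\infty)$ at time $1$ satisfies, with $Q=e^{i\pi\beta}$,
\begin{equation}\label{T1a}
\E\qb\nu r=\lim_{\theta\to p/q}\ \frac{J_{r,0}(\theta)}{Z_{n,m}(\theta)\prod_{k=1}^r(e^{2\pi ik\theta}-1)},\qquad 0\le r\le n.
\end{equation}
Moreover, with $\theta=p/q$ and $g(z)=e^{(z-s)^2/2}\prod_i(z-a_i)$,}
\begin{equation}\label{T1b}
\E\binom{\fl{\nu/q}}j=\Gamma(1+\theta)^n\,\Gamma(1+1/\theta)^m\,{\cal A}_{n,m}[g].
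\end{equation}

The limit in (\ref{T1a}) may be taken from any direction. Indeed the quotient is defined for complex $\theta$ near $p/q$ and is meromorphic there. It stays bounded as $\theta$ increases to $p/q$, so the singularity is removable.

\sect{4}{IV. Scaling at the edge}

We keep $\beta=2p/q$, take $a=0$, and replace $s$ by
\[\tau(s)=2\sqrt N+sN^{-1/6}.\]
Write $\nu_N(s)$ for the number of points above $\tau(s)$. If $z=\sqrt N\,y$ and $y=1+N^{-1/3}\zeta$, then
\[\frac{g(z)}{g(\sqrt N)}=e^{N(f(y)-f(1))-s\zeta},\qquad f(y)=\log y+\frac{(y-2)^2}2,\qquad f'(y)=\frac{(y-1)^2}y.\]
As $N\to\infty$ this tends to
\[g_{\rm Ai}(\zeta)=e^{\zeta^3/3-s\zeta},\]
uniformly for bounded $\zeta$ and $s$.

The limiting contours are the following. Translates in the same group are distinct, and all translations are by nonzero amounts.
\begin{itemize}
\item[(i)] $u_1,\dots,u_{n-r}$ run over upward translates of the path $e^{2\pi i/3}\infty\to0\to+\infty$, numbered from top to bottom.
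\item[(ii)] $u_{n-r+1},\dots,u_n$ run over leftward translates of $e^{-2\pi i/3}\infty\to0\to e^{2\pi i/3}\infty$, numbered from right to left.
\item[(iii)] $v_1,\dots,v_m$ run over rightward translates of $e^{-\pi i/3}\infty\to0\to e^{\pi i/3}\infty$, numbered from right to left.
\end{itemize}
Crossings occur only between (i) and (iii). No difference $u_i-u_j$ with $i<j$, or $v_k-v_l$ with $k<l$, is a negative real number, and the powers remain principal.

To justify passing to the limit, observe from the formula for $f'$ that ${\rm Re}\,f$ increases away from $y=1$ along $[1,\infty)$, and along the paths that go straight from $1$ to $\pm i\sqrt3$ and then horizontally to the left. It decreases along the rays $1+e^{\pm\pi i/3}[0,\infty)$. On each of these paths both $|{\rm Re}\,(f(y)-f(1))|$ and $|f(y)-f(1)|$ are comparable to $\min(|y-1|^3,|y-1|^2)$.

By (a) we may move the contours of $J_{r,0}$ to within $O(N^{-1/3})$ of these paths, in such a way that near $y=1$ they are (i)--(iii) in the variable $\zeta$. The displacement changes $Nf$ by $O(1+\min(|\zeta|^2,N^{1/3}|\zeta|))$, which for large $\zeta$ is small compared with $\min(|\zeta|^3,N^{1/3}|\zeta|^2)$. So the normalized factors $g^{-\theta}$ and $g$ are $O(e^{-c|\zeta|^2})$ on their contours. This is uniform in $N$, for bounded $s$, and for $\theta$ in a small complex disc about $p/q$. The crossings are at fixed points of the $\zeta$-plane, and near them derivatives converge as well. Dominated convergence gives
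\begin{equation}\label{lim1}
g(\sqrt N)^{-\gamma}\,N^{-d/6}\,J_{r,0}(\theta)\to\ints W_{g_{\rm Ai}},
\end{equation}
uniformly on the boundary of the disc. In the same way, at $\theta=p/q$ and for any $n,m$,
\begin{equation}\label{lim2}
\Gamma(1+\theta)^n\,\Gamma(1+1/\theta)^m\,g(\sqrt N)^{-\gamma}\,N^{-d/6}\,{\cal A}_{n,m}[g]\to A_{n,m}(s).
\end{equation}
Here the limiting contours (ii) and (iii), with vertices at $\mp1$, have been opened to the vertical lines of (\ref{A}).

Now take $n=qj$, $m=pj$, and divide (\ref{lim1}) by the denominator in (\ref{T1a}). The left sides become analytic in the disc, so by the maximum principle they converge throughout it. At the center $\gamma=d=0$. Hence $\E\qb{\nu_N(s)}r$ converges to
\begin{equation}\label{M}
M_r(s)=\lim_{\theta\to\beta/2}\ \frac{\ints W_{g_{\rm Ai}}}{Z_{n,m}(\theta)\prod_{k=1}^r(e^{2\pi ik\theta}-1)},\qquad n=q\lceil r/q\rceil,\quad m=p\lceil r/q\rceil .
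\end{equation}
The quotient has a removable singularity, so the limit is also its mean value over a small circle. The function $M_r$ is continuous in $s$, and $M_0=1$. By (\ref{T1b}) and (\ref{lim2}) we have $M_{qj}=A_{qj,pj}$.

In particular $\E\binom{\fl{\nu_N(s)/q}}j$ is bounded in $N$ for every $j$, so every moment of $\nu_N(s)$ is bounded. By \cite{RRV}, $\nu_N(s)\to\nu(s)$ in law for all but countably many $s$. For these $s$ we conclude that
\begin{equation}\label{mom}
\E\qb{\nu(s)}r=M_r(s),\qquad \E\binom{\fl{\nu(s)/q}}j=A_{qj,pj}(s).
\end{equation}
The left sides are right-continuous in $s$, so (\ref{mom}) holds for all $s$.

It remains to invert (\ref{mom}). For this we need a bound, which comes from Onsager's electrostatic argument. Spread each charge $e_\alpha$ uniformly over the unit circle about $z_\alpha$, and call the resulting signed measure $\sigma$. Its total mass is $-\gamma=0$, so $\iint\log|z-z'|\,d\sigma\,d\sigma\le0$. A unit circle has zero self-energy. Spreading cannot decrease $\log|z_\alpha-z_{\alpha'}|$, and it has no effect on a pair of opposite charges, since these are at distance at least $2$. Therefore
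\[\prod_{\alpha<\alpha'}|z_\alpha-z_{\alpha'}|^{2e_\alpha e_{\alpha'}/\theta}\le1\]
in (\ref{A}), and
\begin{equation}\label{ons}
|A_{qj,pj}(s)|\le\frac{C(s)^j}{(qj)!\,(pj)!} .
\end{equation}
By (\ref{mom}), $\nu(s)$ has exponential moments of all orders.

Gauss's binomial theorem gives the identity
\[\sum_{r\ge k}(-1)^{r-k}\,Q^{\binom{r-k}2}\qb rk\qb\nu r=\qb\nu k\prod_{i=0}^{\nu-k-1}(1-Q^i),\]
and the right side is $1$ if $\nu=k$ and $0$ otherwise. The moduli of the terms on the left have sum at most $3^\nu$. So we may take expectations term by term, and we have proved the main result.

\medskip
\noindent{\bf Theorem 2.} {\it Let $\beta=2p/q$ with $p,q$ coprime, let $Q=e^{i\pi\beta}$, and let $M_r$ be given by (\ref{M}) and (\ref{Z}), with the contours {\rm(i)--(iii)}. Then for all real $s$
\begin{equation}\label{F}
F_\beta(s)=\sum_{r\ge0}(-1)^r\,Q^{r(r-1)/2}\,M_r(s).
\end{equation}
More generally, for every $k\ge0$
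\[\Pr(\nu(s)=k)=\sum_{r\ge k}(-1)^{r-k}\,Q^{\binom{r-k}2}\qb rk\,M_r(s),\]
and for every complex $x$
\begin{equation}\label{gen}
\E\,(1-x)^{\fl{\nu(s)/q}}=\sum_{j\ge0}(-x)^j\,A_{qj,pj}(s).
\end{equation}
All three series converge absolutely. For even $\beta$, formula (\ref{F}) is (\ref{even}).}
\medskip

The substitution $z\to-\theta^{-1/3}z$ in $A_{qj,pj}$ exchanges the two kinds of variables. So (\ref{gen}) shows that $\theta^{2/3}$ times the $(qk)$th largest point for $\beta=2p/q$ has the law of the $(pk)$th largest point for $\beta=2q/p$. When $q=1$ this agrees with Forrester's decimation theorem \cite{F1}.

The proof also covers spiked ensembles. Suppose a fixed number of the initial points are $a_i=\sqrt N+N^{1/6}w_i$ and the rest are zero. Up to a constant, which enters only through its $\gamma$th power, $g$ then tends to $g_{\rm Ai}(\zeta)\prod_i(\zeta-w_i)$. We translate all the contours to the right until the $w_i$ lie to the left of (ii). The convergence of the moments and the bound (\ref{ons}) are proved as before, keeping the bent contours at distance $2$ from each other. These moments determine every subsequential limit law of $\nu_N(s)$. So the limit law exists, and it is given by Theorem~2 with this function in place of $g_{\rm Ai}$. For $\beta=2$ these are the distributions of Baik, Ben Arous and P\'ech\'e \cite{BBP}.

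\sect{5}{V. Scaling at the edge for odd $\beta$}

When $\beta$ is odd we have $p=\beta$, $q=2$ and $Q=-1$. Then (\ref{F}) reads
\[F_\beta=1+\sum_{j\ge1}(-1)^j\,(M_{2j}+M_{2j-1}),\]
and $M_{2j}=A_{2j,\beta j}$. The integral for $M_{2j-1}$ has one contour of type (i). We remove it by differentiating in $s$.

Consider (\ref{ens}) with $N+1$ points, and let $\nu^+(x)$ be the number of them above $x$. Since $Q=-1$,
\[\qb{k+1}{2j-1}-\qb k{2j-1}=(-1)^k\qb k{2j-2}.\]
This is the jump of $\qb{\nu^+(x)}{2j-1}$ as $x$ decreases through a point that has $k$ points above it. Summing the jumps and integrating out the other $N$ points gives
\begin{equation}\label{der}
-\frac d{dx}\,\E\qb{\nu^+(x)}{2j-1}=\kappa_N\,e^{-\theta x^2/2}\ \E\Big[(-1)^\nu\qb\nu{2j-2}\prod_{i=1}^N|x-\la_i|^\beta\Big].
\end{equation}
On the right $\nu$ counts the points above $x$ in the $N$-point ensemble. The constant $\kappa_N$ is $N+1$ times the ratio of the normalizing constants of the two ensembles. By Mehta's integral and Stirling's formula,
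\[\kappa_N=\frac{\theta^{\theta N-1/2}\,\Gamma(1+\theta)}{\sqrt{2\pi}\ \Gamma(\theta N+\theta)}\sim\frac{\Gamma(1+\theta)}{2\pi\,\theta^\theta}\,N^{1/2-\theta-\theta N}\,e^{\theta N}.\]

The expectation on the right of (\ref{der}) is the left side of (\ref{merged}) with $n=2j-2$ and $m=\beta j$. For these values $\gamma=\beta$ and $d=6\theta-2$. Since $m=(n+2)\theta$, we may use (\ref{gauss}) with $n+2$ in place of $n$. This reduces (\ref{c}) to
\[c_{n,m}=2\pi\,\theta^{1+3\theta}\,\Gamma(1+\theta)^{n-1}\,\Gamma(1+1/\theta)^m .\]
Now put $x=\tau(s)$, so that $dx=N^{-1/6}ds$ and
\[e^{-\theta x^2/2}\,g(\sqrt N)^{2\theta}=N^{\theta N}e^{-\theta N}e^{\theta(x-2\sqrt N)^2/2}\sim N^{\theta N}e^{-\theta N}.\]
When these are combined with (\ref{lim2}), all the powers of $N$ cancel. We get
\[-\frac d{ds}\,\E\qb{\nu^+(\tau(s))}{2j-1}\to\theta^{1+2\theta}\,A_{2j-2,\,\beta j}(s),\]
uniformly for bounded $s$.

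The expectation on the left tends to $M_{2j-1}(s)$, since changing $N$ to $N+1$ in $\tau$ changes $s$ by $o(1)$. Also $M_{2j-1}(s)\to0$ as $s\to\infty$, by (\ref{mom}) and dominated convergence. Integrating over a finite interval and then sending its upper end to infinity, we find
\[M_{2j-1}(s)=\theta^{1+2\theta}\int_s^\infty A_{2j-2,\,\beta j}(x)\,dx .\]
Together with Theorem~2 this gives the result announced in the introduction.

\medskip
\noindent{\bf Theorem 3.} {\it For every positive integer $\beta$ and all real $s$, the distribution function $F_\beta(s)$ is given by the absolutely convergent series (\ref{even}) if $\beta$ is even, and by (\ref{odd}) if $\beta$ is odd.}
\medskip

For example, when $\beta=1$ we have $A_{0,1}=2\,{\rm Ai}$. So (\ref{odd}) begins with $1-\frac12\int_s^\infty{\rm Ai}(x)\,dx$, in agreement with the formulas for $F_1$ in \cite{TW2,TW3}.

\begin{thebibliography}{99}

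\bibitem{BBP} J. Baik, G. Ben Arous and S. P\'ech\'e, {\it Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices}, Ann. Probab. {\bf 33} (2005).

\bibitem{BF} T. H. Baker and P. J. Forrester, {\it The Calogero--Sutherland model and generalized classical polynomials}, Comm. Math. Phys. {\bf 188} (1997).

\bibitem{BV} A. Bloemendal and B. Vir\'ag, {\it Limits of spiked random matrices I}, Probab. Theory Related Fields {\bf 156} (2013).

\bibitem{CL} E. C\'epa and D. L\'epingle, {\it Diffusing particles with electrostatic repulsion}, Probab. Theory Related Fields {\bf 107} (1997).

\bibitem{De} P. Deift, {\it Some open problems in random matrix theory and the theory of integrable systems. II}, arXiv:1703.04931.

\bibitem{D} P. Desrosiers, {\it Duality in random matrix ensembles for all $\beta$}, Nuclear Phys. B {\bf 817} (2009).

\bibitem{DL1} P. Desrosiers and D.-Z. Liu, {\it Asymptotics for products of characteristic polynomials in classical $\beta$-ensembles}, Constr. Approx. {\bf 39} (2014).

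\bibitem{DL2} P. Desrosiers and D.-Z. Liu, {\it Selberg integrals, super-hypergeometric functions and applications to $\beta$-ensembles of random matrices}, Random Matrices Theory Appl. {\bf 4} (2015).

\bibitem{DF} Vl. S. Dotsenko and V. A. Fateev, {\it Four-point correlation functions and the operator algebra in 2D conformal invariant theories with central charge $c\le1$}, Nuclear Phys. B {\bf 251} (1985).

\bibitem{Ef} K. Efetov, {\it Supersymmetry in Disorder and Chaos}, Cambridge Univ. Press, 1997.

\bibitem{F1} P. J. Forrester, {\it A random matrix decimation procedure relating $\beta=2/(r+1)$ to $\beta=2(r+1)$}, Comm. Math. Phys. {\bf 285} (2009).

\bibitem{F2} P. J. Forrester, {\it Log-Gases and Random Matrices}, Princeton Univ. Press, 2010.

\bibitem{GS} V. Gorin and M. Shkolnikov, {\it Stochastic Airy semigroup through tridiagonal matrices}, Ann. Probab. {\bf 46} (2018).

\bibitem{GIKM} T. Grava, A. Its, A. Kapaev and F. Mezzadri, {\it On the Tracy--Widom$_\beta$ distribution for $\beta=6$}, SIGMA {\bf 12} (2016), 105.

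\bibitem{Ha} Z. N. C. Ha, {\it Exact dynamical correlation functions of Calogero--Sutherland model and one-dimensional fractional statistics}, Phys. Rev. Lett. {\bf 73} (1994).

\bibitem{IP} A. Its and A. Prokhorov, {\it On $\beta=6$ Tracy--Widom distribution and the second Calogero--Painlev\'e system}, arXiv:2010.06733.

\bibitem{Li} Y. Li, {\it On the open question of the Tracy--Widom distribution of $\beta$-ensemble with $\beta=6$}, arXiv:1812.00522.

\bibitem{RRV} J. Ram\'\i rez, B. Rider and B. Vir\'ag, {\it Beta ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc. {\bf 24} (2011).

\bibitem{Ro} M. R\"osler, {\it Generalized Hermite polynomials and the heat equation for Dunkl operators}, Comm. Math. Phys. {\bf 192} (1998).

\bibitem{Ru} I. Rumanov, {\it Painlev\'e representation of Tracy--Widom$_\beta$ distribution for $\beta=6$}, Comm. Math. Phys. {\bf 342} (2016).

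\bibitem{SV} A. N. Sergeev and A. P. Veselov, {\it Generalised discriminants, deformed Calogero--Moser--Sutherland operators and super-Jack polynomials}, Adv. Math. {\bf 192} (2005).

\bibitem{TW1} C. A. Tracy and H. Widom, {\it Level-spacing distributions and the Airy kernel}, Comm. Math. Phys. {\bf 159} (1994).

\bibitem{TW2} C. A. Tracy and H. Widom, {\it On orthogonal and symplectic matrix ensembles}, Comm. Math. Phys. {\bf 177} (1996).

\bibitem{TW3} C. A. Tracy and H. Widom, {\it Matrix kernels for the Gaussian orthogonal and symplectic ensembles}, Ann. Inst. Fourier {\bf 55} (2005).

\end{thebibliography}

\end{document}
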